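\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\def\ZZ{{\mathbf Z}}
\def\NN{{\mathbf N}}
\def\RR{{\mathbf R}}
\def\PP{{\mathbf P}}
\def\FF{{\mathbf F}}
\def\cO{\mathcal{O}}
\def\cM{\mathcal{M}}
\def\cJ{\mathcal{J}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\conv}{conv}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}
\newtheorem{question}[lemma]{Question}

\begin{document}

\title[Oda's conjecture for ample and nef line bundles]{Counterexamples to Oda's conjecture for an ample and a nef line bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct smooth projective toric varieties $X$, with an ample line bundle $L$ and a nef and big line bundle $N$, such that the multiplication map $H^0(X,L)\otimes H^0(X,N)\to H^0(X,L\otimes N)$ is not surjective. This disproves the strong form of Oda's conjecture. The failure can be made to persist for all powers of $L$ and $N$ up to any given bound. The varieties are built from bipartite graphs of large degree and large girth. The case of two ample line bundles remains open.
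\end{abstract}

\keywords{Toric variety, multiplication map, smooth polytope, Minkowski sum}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective toric variety, $L$ an ample line bundle on $X$, and $N$ a nef line bundle. Then $L$ is very ample and $N$ is globally generated. Oda's conjecture, which originates in his 1997 problem list \cite{Oda}, predicts that the multiplication map
\begin{equation}\label{mult}
H^0(X,L)\otimes H^0(X,N)\longrightarrow H^0(X,L\otimes N)
\end{equation}
is surjective. In terms of convex geometry, let $P_1$ be a smooth lattice polytope and $P_2$ a lattice polytope whose normal fan coarsens that of $P_1$. The conjecture says that every lattice point of $P_1+P_2$ is the sum of a lattice point of $P_1$ and a lattice point of $P_2$. This is the formulation of \cite{HNPS}, and it is the strongest of the three forms listed in \cite{CLL}. The two weaker forms require $N$ to be ample, or to be a power of $L$.

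The conjecture was proved for surfaces by Fakhruddin \cite{Fakhruddin}, and Haase, Nill, Paffenholz and Santos showed that smoothness is not needed in that dimension \cite{HNPS}. It holds for towers of toric projective bundles, by work of Ikeda \cite{Ikeda}; see also \cite{CLL}. In any dimension $n$, Haase and Hofmann proved surjectivity when $L\otimes N^{-n}$ is nef \cite{HH}. Hering, Musta\c{t}\u{a} and Payne \cite{HMP} approached the problem through the kernel $\cM_N$ of the evaluation map of $N$. They showed, for ample $N$, that $\cM_N\otimes L$ is nef, and asked for conditions on such bundles that force their higher cohomology to vanish.

The main result of this paper, Theorem~\ref{main}, is that the conjecture is false. To a bipartite graph we attach a smooth projective toric variety $X$, an ample line bundle $L$, and a nef and big line bundle $N$. If the graph is regular of degree $d$ and has girth $g$, we prove that
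$$H^0(X,L^a)\otimes H^0(X,N^b)\longrightarrow H^0(X,L^a\otimes N^b)$$
is not surjective for any positive integers $a\leq d/110$ and $b<g/6$. Since $d$ and $g$ can both be arbitrarily large, no fixed powers of $L$ and $N$ repair the conjecture. The examples are explicit but large: the one we write down for $a=b=1$ has dimension $113^4-1$. The proof requires no computer calculation. Our line bundles $N$ are not ample, so we do not settle the two weaker forms of the conjecture, which are \cite[Question~4.1]{HMP} and the projective normality of smooth toric varieties.

The idea is to use one coordinate for each edge of the graph. Parity conditions at the vertices on one side, and inequalities at the vertices on the other side, force every squarefree monomial section of $N^b$ to contain a short cycle. If the girth is large, then there are no such sections. On the other hand, the resulting singularities have a resolution with an ample line bundle whose degree is proportional to the number of \emph{vertices} of the graph. When the graph has many more edges than vertices, this leaves room for a squarefree monomial section of $L^a\otimes N^b$, and such a section cannot be a product.

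Cycles in graphs are a familiar obstruction to normality for singular toric varieties \cite{OH}. The new point is the small cost of the resolution, which is constructed in Sections~\ref{polyhedron} and~\ref{slices}. The main theorem is proved in Section~\ref{maps}. In Section~\ref{applications} we deduce that the bundles $\cM_N\otimes L^a$ can be ample, with arbitrarily large Seshadri constant, and have nonzero $H^1$. We also obtain a Fano hypersurface in a smooth toric Fano variety that has no nef partition. We close with some open questions.

\section{A smooth polyhedron attached to a bipartite graph}\label{polyhedron}

The ground field $k$ is algebraically closed, of any characteristic. We use the standard dictionary between toric varieties and polyhedra, for which see \cite{CLS}.

Let $\Gamma$ be a finite simple bipartite graph with $v$ vertices, all of degree at least two. We call the vertices on one side \emph{rows} and those on the other side \emph{columns}. The edges of $\Gamma$ are called \emph{cells}, to distinguish them from edges of polyhedra, and $E$ is the set of cells. We identify a row or a column with the set of its cells, and write $f\sim e$ if $e$ and $f$ are distinct cells in the same column. Standard basis vectors are denoted by $\delta_e$. For a vector $x$ and a set of indices $I$, we put $x(I)=\sum_{e\in I}x_e$.

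Consider the lattice
$$\Lambda=\{x\in\ZZ^E\mid x(r)\text{ is even for every row }r\}$$
and the linear function $\ell(x)=\frac12x(E)$, which maps $\Lambda$ onto $\ZZ$. For each cell $e$, define an affine function on $\RR^E$ by
$$y_e=6-x_e+2\sum_{f\sim e}x_f.$$
Let $\Pi\subset\RR^E$ be given by the inequalities
\begin{equation}\label{defPi}
x_e\geq0,\qquad y_e\geq 0,\qquad \sum_{f\in r}\min\{x_f,y_f\}\geq 2,
\end{equation}
for all cells $e$ and all rows $r$. The last condition is equivalent to the linear inequalities $\sum_{f\in r}z_f\geq2$, for all choices $z_f\in\{x_f,y_f\}$. Hence $\Pi$ is a convex polyhedron. It contains $(1,\ldots,1)$, and its recession cone is
\begin{equation}\label{defR}
R=\Big\{x\in\RR^E\ \Big|\ 0\leq x_e\leq 2\sum_{f\sim e}x_f\text{ for all }e\Big\}.
\end{equation}
This cone has full dimension, since $(1,\ldots,1)$ lies in its interior.

\begin{proposition}\label{vertices}
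For every vertex $p$ of $\Pi$ there are affine functions $t_e$, for $e\in E$, such that the following hold.
\begin{enumerate}
\item[i)] The map $t=(t_e)$ is an affine automorphism of $\RR^E$ with $t(p)=0$ and $t(\Lambda)=\ZZ^E$. Near $p$, the polyhedron $\Pi$ is defined by the inequalities $t_e\geq0$. In particular, $\Pi$ is a smooth polyhedron with vertices in $\Lambda$.
\item[ii)] Every row $r$ has a distinguished cell $e$ for which
$$t_e=\frac12\Big(\sum_{f\in r}z_f-2\Big),\quad\text{with all }z_f\in\{x_f,y_f\}.$$
For every other cell $e$, we have $t_e=x_e$ or $t_e=y_e$.
\end{enumerate}
Moreover,
\begin{enumerate}
\item[iii)] $\ell(p)\leq 3v$;
\item[iv)] if $u\in\Lambda$ is the primitive direction of an unbounded edge of $\Pi$ starting at $p$, then $u=4\delta_e+2\delta_f$ for some $f\sim e$, so that $\ell(u)=3$.
\end{enumerate}
\end{proposition}

\begin{proof}
Call a cell $e$ \emph{flipped} if $y_e(p)<x_e(p)$. This means that $p_e>3+\sum_{f\sim e}p_f$, so each column has at most one flipped cell. Put $z_e=y_e$ if $e$ is flipped, and $z_e=x_e$ otherwise. In each column, the map $z=(z_e)$ is either the identity or an affine reflection that changes only the flipped coordinate. Thus $z$ is an involution of $\RR^E$ preserving $\ZZ^E$. It is congruent to the identity modulo $2$, so $z(\Lambda)=\Lambda$.

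We claim that near $p$ the polyhedron $\Pi$ is defined by
\begin{equation}\label{local}
z_e\geq 0\ \text{ for all cells }e,\qquad \sum_{f\in r}z_f\geq2\ \text{ for all rows }r.
\end{equation}
We have $x_e(p)+y_e(p)\geq6$, and $z_e(p)$ is the smaller of these two numbers. The larger one is therefore positive, and imposes no condition near $p$. If the inequality in (\ref{defPi}) for a row $r$ is strict at $p$, then both it and its counterpart in (\ref{local}) hold near $p$. If it is an equality at $p$, then for every $f\in r$ we have $z_f(p)\leq2$, while the other function is at least $4$ at $p$. In that case $\min\{x_f,y_f\}=z_f$ near $p$. This proves the claim.

In the coordinates $z$, the system (\ref{local}) defines a product of polyhedra, one for each row, and $z(p)$ is a vertex of this product. Hence each row $r$ has one cell $e(r)$ with $z_{e(r)}(p)=2$, and $z_e(p)=0$ for its other cells. Set
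$$t_{e(r)}=\frac12\Big(\sum_{f\in r}z_f-2\Big),\qquad t_e=z_e\ \text{ for }e\in r\smallsetminus\{e(r)\}.$$
These functions take integer values at $x$ if and only if $z(x)\in\Lambda$. We get i) and ii).

If a column $c$ has no flipped cell, then $x(c)=z(c)$. If it has the flipped cell $e$, then $x(c)=6-z_e+3\sum_{f\sim e}z_f$. In both cases $x(c)\leq 6+3z(c)$ at $p$. Since $z(r)=2$ at $p$ for every row, summing over the columns gives $p(E)\leq 6v$. This is iii).

In the coordinates $z$, the primitive edge directions at $p$ are $2\delta_{e(r)}$ and $\delta_e-\delta_{e(r)}$, for $e\in r\smallsetminus\{e(r)\}$. The direction $u$ of an unbounded edge lies in $R$, where the linear parts of all the $z_e$ are nonnegative. Thus $u$ has $z$-coordinates $2\delta_f$ for some $f$. If the column of $f$ has no flipped cell, then $u=2\delta_f$. If $f$ is flipped, then $u=-2\delta_f$. Neither vector lies in $R$. Therefore some $e\sim f$ is flipped, and $u=4\delta_e+2\delta_f$.
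\end{proof}

By i), at each vertex we can write
\begin{equation}\label{weights}
\ell=\ell(p)+\sum_{e\in E}c_et_e,\qquad c_e\in\ZZ.
\end{equation}

\begin{lemma}\label{nonzero}
There is a cell $e$ such that $t_e\neq x_e$ and $c_e$ is not divisible by $3$.
\end{lemma}

\begin{proof}
Let $f$ be the distinguished cell of some row, so that $t_f\neq x_f$. Translation by $2\delta_f\in\Lambda$ increases $\ell$ by $1$ and changes every $t_e$ by an integer. It does not change those $t_e$ that are equal to $x_e$. Hence $1$ is an integer combination of the $c_e$ with $t_e\neq x_e$.
\end{proof}

\section{Slices and their resolutions}\label{slices}

We now cut $\Pi$ by a hyperplane lying above all of its vertices. Let $n=\#E-1$, and let $M=\Lambda\cap\ker\ell$, a lattice of rank $n$. For real $\sigma>3v$, put
$$P(\sigma)=3\cdot\big(\Pi\cap\{\ell=\sigma\}\big),\qquad Q=R\cap\{\ell=3\}.$$
These are polytopes of dimension $n$, contained in $\RR^E_{\geq0}$ and parallel to $M_\RR$.

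\begin{lemma}\label{slice}
The normal fan $\Delta$ of $P(\sigma)$ is independent of $\sigma$, and
$$P(\sigma+\tau)=P(\sigma)+\tau Q\quad\text{for all }\tau\geq0.$$
The vertices of $Q$ lie in $\Lambda$, and so do those of $P(\sigma)$ when $\sigma$ is an integer.
\end{lemma}

\begin{proof}
By Proposition~\ref{vertices}, the hyperplane $\{\ell=\sigma\}$ misses the bounded edges of $\Pi$, and meets each unbounded edge $p+\RR_{\geq0}u$ in one interior point. So the vertices of $P(\sigma)$ are the points
$$3p+(\sigma-\ell(p))u.$$
They lie in $\Lambda$ for integer $\sigma$, and their tangent cones do not depend on $\sigma$.

It follows that the support function of $P(\sigma)$ is $\phi+\sigma\psi$, where $\phi$ and $\psi$ are given on the maximal cones of $\Delta$ by the vectors $3p-\ell(p)u$ and $u$, respectively. Dividing by $\sigma$ and letting $\sigma$ go to infinity, we see that $\psi$ is the support function of the convex hull $Q'$ of the vectors $u$. Thus $P(\sigma+\tau)=P(\sigma)+\tau Q'$. We have $Q'\subseteq Q$. Conversely, $P(\sigma)+Q\subseteq P(\sigma+1)=P(\sigma)+Q'$, which gives $Q\subseteq Q'$.
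\end{proof}

Let $Y$ be the projective toric variety with character lattice $M$ and fan $\Delta$. Put
$$s=3v+1,\qquad P=P(s).$$
After translating them into $M_\RR$ by vectors of $\Lambda$, the polytopes $P$ and $Q$ define an ample line bundle $A$ and a nef and big line bundle $B$ on $Y$. We suppress these translations. For $i,j\geq0$, the space $H^0(Y,A^i\otimes B^j)$ then has a basis of monomials $\chi^x$ with $x\in(iP+jQ)\cap\Lambda$, and monomials multiply by adding exponents.

The charts of $Y$ are easy to describe. Consider the vertex of $P$ given by an unbounded edge $p+\RR_{\geq0}u$. Number the functions of Proposition~\ref{vertices} as $t_0,\ldots,t_n$, so that $t_1,\ldots,t_n$ vanish on this edge. In (\ref{weights}) we then have $c_0=\ell(u)=3$. Hence the linear parts of $t_1,\ldots,t_n$ give an identification
\begin{equation}\label{chart}
M=\Big\{m\in\ZZ^n\ \Big|\ \sum_{i=1}^nc_im_i\equiv 0\pmod 3\Big\},
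\end{equation}
and the chart is $U=\Spec k[S]$, with $S=M\cap\NN^n$. Let $I_1$ and $I_2$ be the sets of indices $i$ with $c_i\equiv1$ and $c_i\equiv2$ modulo $3$, and let $I=I_1\cup I_2$. If $\#I\leq1$, then $U$ is smooth. Otherwise $U$ is resolved in the same way as a surface singularity of type $A_2$, with repeated variables.

\begin{lemma}\label{cubic}
Suppose that $\#I\geq2$. Let $G\subset S$ be the set of vectors $m\in\NN^n$ supported on $I$ such that $(m(I_1),m(I_2))$ is $(3,0)$, $(1,1)$ or $(0,3)$. The singular locus of $U$ is irreducible, its radical ideal is generated by the $\chi^m$ with $m\in G$, and the normalized blowup of this ideal is smooth.
\end{lemma}

\begin{proof}
The dual of $M$ is $\ZZ^n+\ZZ\cdot\frac13(c_1,\ldots,c_n)$. The standard basis vectors are primitive in this lattice, because $\#I\geq2$. A set of them spans a singular cone exactly when its set of indices contains $I$. So the singular locus is the orbit closure corresponding to $I$, and its ideal is spanned by the $\chi^m$ with $m\in S$ and $m(I)>0$. Such an $m$ satisfies $m(I_1)\equiv m(I_2)\pmod 3$, so it is the sum of an element of $G$ and an element of $S$.

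The normalized blowup is given by the normal fan of $\conv(G)+\RR^n_{\geq0}$. A vertex $\gamma$ of this polyhedron has the form $3\delta_i$ with $i\in I$, or $\delta_i+\delta_j$ with $i\in I_1$ and $j\in I_2$. The tangent cone at $\gamma$ is generated by $S$ and $G-\gamma$. The linear functions
$$\lambda_1(m)=\frac{m(I_1)+2m(I_2)}3,\qquad\lambda_2(m)=\frac{2m(I_1)+m(I_2)}3$$
are integral on $M$, nonnegative on $S$, and at least $1$ on $G$.

Suppose that $\gamma=3\delta_i$ with $i\in I_1$; the case $i\in I_2$ is symmetric. The tangent cone contains the following $n$ vectors of $M$:
$$3\delta_i,\quad \delta_{i'}-\delta_i\ (i'\in I_1\smallsetminus\{i\}),\quad\delta_j-2\delta_i\ (j\in I_2),\quad\delta_l\ (l\notin I).$$
The dual basis consists of $\lambda_1$ and the coordinates other than $m_i$.

Suppose that $\gamma=\delta_i+\delta_j$. The tangent cone contains $2\delta_j-\delta_i$ and $2\delta_i-\delta_j$, as well as
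$$\delta_{i'}-\delta_i\ (i'\in I_1\smallsetminus\{i\}),\quad\delta_{j'}-\delta_j\ (j'\in I_2\smallsetminus\{j\}),\quad\delta_l\ (l\notin I).$$
Now the dual basis consists of $\lambda_1$, $\lambda_2$, and the coordinates other than $m_i$ and $m_j$.

In both cases the functions in the dual basis are integral on $M$, and nonnegative on $S$ and on $G-\gamma$. Therefore the listed vectors form a basis of $M$ and generate the tangent cone.
\end{proof}

Let $\cJ\subset\cO_Y$ be the radical ideal of the singular locus, and let $\pi\colon X\to Y$ be its normalized blowup. Write $\cJ\cdot\cO_X=\cO_X(-F)$, and define
\begin{equation}\label{defLN}
L=\pi^*A^3\otimes\cO_X(-F),\qquad N=\pi^*B.
\end{equation}

\begin{proposition}\label{XLN}
The toric variety $X$ is smooth and projective, of dimension $\#E-1$. The line bundle $L$ is ample, $N$ is nef and big, and $L\otimes N^{-1}$ is nef.
\end{proposition}

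\begin{proof}
Smoothness follows from Lemma~\ref{cubic}, and $N$ is nef and big because $B$ is.

We next show that $A^2\otimes\cJ$ is globally generated. The components of the singular locus of $Y$ correspond to faces of $P$, which we call singular faces. By Lemma~\ref{cubic}, each vertex of $P$ lies on at most one of them. If $q$ and $q'$ are lattice points of $P$, then $\chi^{q+q'}$ is a section of $A^2\otimes\cJ$ unless $q$ and $q'$ lie on a common singular face.

Let $q$ be a vertex of $P$. If its chart is smooth, then $\chi^{2q}$ is a section of $A^2\otimes\cJ$ that generates this sheaf on the chart. Otherwise, use the coordinates (\ref{chart}). For $i\in I$, the vector $3\delta_i$ is a primitive edge direction of the lattice polytope $P$ at $q$, so $q+3\delta_i\in P$. By convexity, $q+m\in P$ for all $m\in G$. The point $q+m$ is not on the singular face through $q$. Hence the $\chi^{2q+m}$ are sections of $A^2\otimes\cJ$, and they generate it on the chart.

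It follows that the blowup of $\cJ$ embeds in $Y\times\PP(H^0(Y,A^2\otimes\cJ))$. The induced morphism from $X$ to this product is finite, and $L$ is the pullback of $A\boxtimes\cO(1)$. So $L$ is ample.

Finally, the class $A-\tau B$ is ample for rational $0\leq\tau<1$, as it corresponds to $P(s-\tau)$. Thus $A\otimes B^{-1}$ is nef. Since $L\otimes N^{-1}$ is the product of its pullback with the globally generated bundle $\pi^*A^2\otimes\cO_X(-F)$, it is nef as well.
\end{proof}

\section{Multiplication maps that are not surjective}\label{maps}

Recall that the \emph{girth} of a graph is the length of its shortest cycle.

\begin{theorem}\label{main}
Let $\Gamma$ be a $d$-regular bipartite graph of girth $g$, and let $X$, $L$ and $N$ be as in Proposition~\ref{XLN}. If $a$ and $b$ are positive integers with $110a\leq d$ and $6b<g$, then the multiplication map
$$H^0(X,L^a)\otimes H^0(X,N^b)\longrightarrow H^0(X,L^a\otimes N^b)$$
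is not surjective.
\end{theorem}

We first construct the section that will be missed.

\begin{lemma}\label{squarefree}
Under the hypotheses of the theorem, there is a vector $w\in\{0,1\}^E\cap\Lambda$ such that $\chi^w$ is a section of $A^{3a}\otimes B^b\otimes\cJ^a$.
\end{lemma}

\begin{proof}
We choose $w\in\{0,1\}^E$ such that every row sum $w(r)$ is even and at least $24a$, and such that
\begin{equation}\label{total}
w(E)=18as+6b=54av+18a+6b.
\end{equation}
To see that this is possible, note that there are $v/2$ rows, and each can be given any even sum between $24a$ and $110a$. This realizes every even total between $12av$ and $55av$. A vertex on a shortest cycle has $d-2$ neighbors off that cycle, so $v\geq g+d-2\geq 6b+18$. Hence $18a+6b\leq av$, and the total (\ref{total}) is in the required range.

We have $w\in\Lambda$, and Lemma~\ref{slice} gives
$$3aP+bQ=3aP\Big(s+\frac b{3a}\Big)=(9a\Pi)\cap\{\ell=9as+3b\}.$$
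Put $\bar w=w/(9a)$. For every cell $e$,
\begin{equation}\label{ybound}
9a\,y_e(\bar w)=54a-w_e+2\sum_{f\sim e}w_f\geq 54a-1\geq 3a.
\end{equation}
In particular $y_e(\bar w)\geq x_e(\bar w)$. For every row $r$ and all choices $z_f\in\{x_f,y_f\}$, we therefore have
\begin{equation}\label{rowbound}
9a\cdot\frac12\Big(\sum_{f\in r}z_f(\bar w)-2\Big)\geq\frac{w(r)-18a}2\geq3a.
\end{equation}
Thus $\bar w\in\Pi$. Together with (\ref{total}), this shows that $\chi^w$ is a section of $A^{3a}\otimes B^b$.

It remains to check that this section lies in $\cJ^a$ on each singular chart. In the coordinates (\ref{chart}), it is the local generator of the line bundle times $\chi^m$, where $m_i=9a\,t_i(\bar w)$ for $1\leq i\leq n$. Take the index $i$ given by Lemma~\ref{nonzero}. Since $c_0=3$, we have $i\in I$. By Proposition~\ref{vertices}~ii), one of (\ref{ybound}) and (\ref{rowbound}) applies to $t_i$, so $m_i\geq3a$. Hence $\chi^m$ is divisible in $k[S]$ by the $a^{\rm th}$ power of $\chi^{3\delta_i}$, which is an element of $\cJ$.
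\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $w$ be as in the lemma. By (\ref{defLN}), the pullback of $\chi^w$ is a section of $L^a\otimes N^b$. Since $\pi_*\cO_X=\cO_Y$, we have
$$H^0(X,L^a)\subseteq H^0(Y,A^{3a}),\qquad H^0(X,N^b)=H^0(Y,B^b).$$
If $\chi^w$ is in the image of the multiplication map, it follows that $w=x+x'$ with $x\in 3aP\cap\Lambda$ and $x'\in bQ\cap\Lambda$.

Both $x$ and $x'$ have nonnegative integer entries, so all entries of $x'$ are $0$ or $1$. As $\ell(x')=3b$, the support of $x'$ is a subgraph $\Gamma'$ of $\Gamma$ with exactly $6b$ cells. No row has degree one in $\Gamma'$, because $x'\in\Lambda$. No column has degree one in $\Gamma'$, because $x'$ satisfies the inequalities (\ref{defR}). Therefore $\Gamma'$ contains a cycle. This cycle has length at most $6b<g$, a contradiction.
\end{proof}

\begin{corollary}\label{powers}
For every positive integer $h$, there is a smooth projective toric variety $X$, with an ample line bundle $L$ and a nef and big line bundle $N$, such that
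$$H^0(X,L^a)\otimes H^0(X,N^b)\longrightarrow H^0(X,L^a\otimes N^b)$$
fails to be surjective for all $1\leq a,b\leq h$.
\end{corollary}

\begin{proof}
By a theorem of Erd\H{o}s and Sachs \cite{ES}, there are finite regular graphs of any given degree $d\geq 3$ and of arbitrarily large girth. Take one with $d=110h$ and girth greater than $6h$. Its bipartite double cover has the same degree and no smaller girth, so Theorem~\ref{main} applies.
\end{proof}

\begin{example}\label{explicit}
For $b=1$ we can use the following graphs of Wenger \cite{Wenger}. Let $q$ be a prime power. The rows are the $q^3$ points of $\FF_q^3$. The columns are the $q^3$ affine lines with direction $(1,\theta,\theta^2)$ for some $\theta\in\FF_q$. The cells are the incident pairs, so the graph is $q$-regular and has $q^4$ cells.

There is no cycle of length four, since two points lie on at most one line. A cycle of length six would give a triangle, and hence three distinct coplanar directions. This is excluded by the Vandermonde determinant. So the girth is at least eight, and Theorem~\ref{main} applies with $b=1$ and all $a\leq q/110$. For $q=113$ we obtain a smooth projective toric variety of dimension $113^4-1$ on which (\ref{mult}) is not surjective.
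\end{example}

\begin{remark}\label{long}
In the example, $n=q^4-1$, and $L^a\otimes N^{-a}$ is nef by Proposition~\ref{XLN}. Consequently, in the sufficient condition of \cite{HH} that $L\otimes N^{-n}$ be nef, the exponent $n$ cannot be replaced by any function that is $o(n^{1/4})$, even on smooth varieties.
\end{remark}

\begin{remark}\label{notample}
The line bundle $N$ is never ample. Indeed, reversing the proof of Proposition~\ref{vertices}, any choice of a distinguished cell in each row and of at most one flipped cell in each column gives a vertex of $\Pi$. Whenever $f$ is distinguished and $e\sim f$ is flipped, an unbounded edge with direction $4\delta_e+2\delta_f$ starts at this vertex. So several vertices of $P$ correspond to the same vertex of $Q$. The proof of the theorem relies on this degeneration, since it is the absence of a constant term in (\ref{defR}) that rules out columns of degree one.
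\end{remark}

\section{The bundles $\cM_N$ and nef partitions}\label{applications}

For a nef line bundle $N$ on a complete toric variety $X$, let $\cM_N$ be the toric vector bundle defined by
\begin{equation}\label{kernel}
0\to\cM_N\to H^0(X,N)\otimes\cO_X\to N\to0.
\end{equation}
In \cite[Example~4.9]{HMP}, an ample twist of such a bundle has nonzero $H^1$ on a singular toric variety. We show that this also happens on smooth varieties, and that no fixed lower bound on the Seshadri constant prevents it.

We use two results from that paper. A toric vector bundle is ample if and only if its restriction to every invariant curve is ample \cite[Theorem~2.1]{HMP}. On a smooth variety, the Seshadri constant of a nef toric vector bundle is the smallest degree of a summand in these restrictions \cite[Corollary~3.3]{HMP}.

\begin{corollary}
For every positive integer $h$, there is a smooth projective toric variety $X$, with a nef line bundle $N$ and an ample line bundle $L'$, such that $\cM_N\otimes L'$ is ample, has Seshadri constant at least $h$, and satisfies $H^1(X,\cM_N\otimes L')\neq0$.
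\end{corollary}

\begin{proof}
Take $q\geq110(h+1)$ in Example~\ref{explicit}, and let $L'=L^{h+1}$. Tensoring (\ref{kernel}) with $L'$ embeds the nonzero cokernel of the multiplication map in $H^1(X,\cM_N\otimes L')$.

Let $C$ be an invariant curve. Since $N$ is nef, the map $H^0(X,N)\to H^0(C,N|_C)$ is surjective. As in \cite[Corollary~4.8]{HMP}, it follows that $\cM_N|_C$ is the direct sum of a trivial bundle and $\cM_{N|_C}\simeq\cO_{\PP^1}(-1)^{\oplus(N\cdot C)}$. Every summand of $(\cM_N\otimes L')|_C$ thus has degree at least $h$.
\end{proof}

Our second application concerns mirror symmetry. A \emph{nef partition} for a hypersurface with nef class $N$ in a smooth toric variety is a set of distinct invariant prime divisors whose sum has class $N$. Givental's Landau--Ginzburg model for a Fano hypersurface is written down from such a set; see \cite{Givental} and \cite{PS}.

\begin{corollary}\label{Fano}
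There is a smooth toric Fano variety $X'$ with a nef line bundle $N'$ such that $\omega_{X'}^{-1}\otimes N'^{-1}$ is ample, but no sum of distinct invariant prime divisors has class $N'$.
\end{corollary}

\noindent In characteristic zero, a general member of $|N'|$ is therefore smooth, has ample anticanonical bundle, and has no nef partition.

\begin{proof}
Start with $X$, $L$ and $N$, and a monomial $\chi^w$ that is not in the image of (\ref{mult}). Consider the face of the polytope of $L\otimes N$ that contains $w$ in its relative interior. It is the sum of a face of the polytope of $L$ and a face of the polytope of $N$, and $w$ is not a sum of lattice points of these two faces. After replacing $X$ by the corresponding smooth invariant subvariety, we may thus assume that the divisor of $\chi^w$ is $D=\sum_\rho d_\rho D_\rho$, with $d_\rho\geq1$ for every invariant prime divisor $D_\rho$. No divisor $D'$ with $0\leq D'\leq D$ has class $N$, since such a divisor would give a factorization of $\chi^w$.

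We now apply the wedge construction (see \cite{BBCG}), in the language of quotients \cite[Chapters~5 and~14]{CLS}. The variety $X$ is the quotient, with respect to any ample class, of an affine space by the torus $H$ with character group $\Pic(X)$. The weights of the coordinates are the classes $[D_\rho]$. Form a larger affine space by repeating the coordinate of weight $[D_\rho]$ exactly $d_\rho$ times.

The semistability and the stabilizer of a point depend only on the set of weights of its nonzero coordinates. Hence the new semistable locus is again the same for all ample classes on $X$, its complement has codimension at least two, and $H$ acts freely on it. The weights still lie in an open half-space. So the quotient $X'$ is a smooth projective toric variety with $\Pic(X')=\Pic(X)$, and its invariant prime divisors correspond to the new coordinates. Classes that are ample on $X$ are ample on $X'$, and the same then holds for nef classes.

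Let $L'$ and $N'$ correspond to $L$ and $N$. The anticanonical class of $X'$ is $\sum_\rho d_\rho[D_\rho]$, so $\omega_{X'}^{-1}\simeq L'\otimes N'$. A sum of distinct invariant prime divisors of class $N'$ would give a divisor $0\leq D'\leq D$ of class $N$ on $X$, and there is none.
\end{proof}

\section{Open questions}

By Remark~\ref{notample}, the following case of Oda's problem is not decided by our examples. It is the case in which Oda expressed particular hope for a positive answer.

\begin{question}[\cite{Oda}, \cite{HMP}]
Is (\ref{mult}) surjective when $X$ is smooth and both $L$ and $N$ are ample?
\end{question}

\noindent One can also ask this when $N$ is only assumed to have a smooth polytope, for instance a unimodular simplex.

We have made no effort to optimize the constants in Theorem~\ref{main}. In any case, the method needs a graph with many more edges than vertices and no short cycles, so it seems unlikely to reach small dimensions.

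\begin{question}
What is the smallest dimension in which (\ref{mult}) can fail to be surjective, with $X$ smooth, $L$ ample and $N$ nef?
\end{question}

Finally, let $e(n)$ be the least nonnegative integer $e$ such that (\ref{mult}) is surjective on every smooth projective toric variety of dimension at most $n$, whenever $L$ is ample and both $N$ and $L\otimes N^{-e}$ are nef. Oda's conjecture is the statement that $e(n)=0$. By \cite{HH} and Remark~\ref{long}, there is a constant $c>0$ such that $cn^{1/4}\leq e(n)\leq n$ for all large $n$.

\begin{question}
Does $e(n)$ grow linearly in $n$?
\end{question}

\end{document}
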